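\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gt}{\ensuremath{\mathrm{G}_2}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Classification of cohomogeneity one \gt--manifolds]{The classification of complete cohomogeneity one \gt--manifolds: \gt\ analogues of the Atiyah--Hitchin space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete simply connected manifolds with holonomy \gt\ on which a compact Lie group acts with cohomogeneity one. The answer was known for simple groups and for $\SU(2)\times\SU(2)\times\U(1)$. Exactly one further $1$-parameter family occurs, the family $\mathbb{A}_7$ of dihedral asymptotically locally conical (ALC) metrics, whose existence had been proved only near one of its two ends. We construct the whole family and show that it contains exactly one metric for each length of the circle at infinity. As this length grows the metrics converge to an asymptotically conical (AC) one. As it shrinks they collapse to a quotient of the Stenzel metric, and Atiyah--Hitchin metrics bubble off along a $3$-sphere.
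\end{abstract}

\maketitle

\section{Introduction}

The first complete metrics with holonomy \gt, found by Bryant and Salamon \cite{BS} on $\Lambda^2_-S^4$, $\Lambda^2_-\mathbb{CP}^2$ and $S^3\times\R^4$, have cohomogeneity one: a compact group acts isometrically with generic orbits of codimension one. Cleyton and Swann \cite{CS} proved that the first two are the only examples for which the group is simple. The group $\SU(2)^2\times\U(1)$ is much richer. Following \cite{BGGG,Bog}, Foscolo, Haskins and Nordstr\"om \cite{FHN} determined all its complete simply connected examples. Besides the third Bryant--Salamon metric, these are two families $\mathbb{B}_7$ and $\mathbb{D}_7$ of ALC metrics on $S^3\times\R^4$ and, for all coprime $m,n>0$, one AC metric and one family of ALC metrics on an $\R^2$--bundle $M_{m,n}$ over $S^2\times S^3$.

Their analysis uses the factor $\U(1)$ to reduce to a single second-order equation, and leaves two problems open for the group $\SU(2)^2$. First, on $S^3\times\R^4$ there are local solutions with no additional circle symmetry, which were expected to be incomplete \cite[end of \S6]{FHN}. Secondly, Hori, Hosomichi, Page, Rabad\'an and Walcher \cite{HHPRW} predicted numerically a family $\mathbb{A}_7$ of complete metrics with no such symmetry on $M_{1,1}\simeq S^3\times\mathcal{O}_{\mathbb{P}^1}(-4)$. Recently Foscolo, Haskins and Nordstr\"om \cite{FHN2} constructed the members of $\mathbb{A}_7$ whose asymptotic circle is sufficiently long, by desingularising a conically singular space, and proved that they are locally unique. The rest of the family, and the question of whether there are any other examples, remained open.

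\subsection*{Main results}
Our first theorem makes no assumption on the compact group.

\begin{mtheorem}\label{A}
Let $(M,g)$ be a complete simply connected Riemannian $7$-manifold with holonomy \gt\ on which a compact Lie group acts isometrically with cohomogeneity one. Up to scale, $(M,g)$ is isometric to one of the following:
\begin{enumerate}
\item one of the three Bryant--Salamon metrics;
\item a member of the family $\mathbb{B}_7$ or $\mathbb{D}_7$ on $S^3\times\R^4$;
\item the AC metric or one of the ALC metrics of \cite{FHN} on some $M_{m,n}$;
\item one of the metrics $g_\ell$ of Theorem \ref{B}.
\end{enumerate}
\end{mtheorem}

In particular, the local solutions on $S^3\times\R^4$ mentioned above are all incomplete. We do not consider actions of noncompact groups.

\subsection*{The $\mathbb{A}_7$ family}
An ALC end is modelled on a circle bundle over a cone, with fibres of constant length. It is \emph{cyclic} if the fibres can be oriented consistently and \emph{dihedral} otherwise. The ALC metrics in (2) and (3) are cyclic. Below, $e_i,e_i'$ are the standard left-invariant $1$-forms on the two factors of $\SU(2)^2$. We fix the scale of the $3$-form $\varphi$ by requiring that its cohomology class on the principal orbits be $[e'_{123}]-[e_{123}]$.

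\begin{mtheorem}\label{B}
For every $\ell\in(0,\infty)$ there is a complete $\SU(2)^2$--invariant metric $g_\ell$ with holonomy \gt\ on $M_{1,1}$, normalised as above, which has a dihedral ALC end with asymptotic circle of length $2\pi\ell$. The metrics $g_\ell$ depend continuously on $\ell$, and no two are homothetic.
\end{mtheorem}

By Theorem \ref{A} there is thus exactly one normalised dihedral example for each $\ell$, and the metrics of \cite{FHN2} belong to this family.

\subsection*{Degenerations}
In \cite{FHN2}, following the heuristics of \cite{HHPRW}, the end of the family not constructed there is expected to collapse to a quotient of Stenzel's Calabi--Yau metric on $T^*S^3$ \cite{CdlO,St}, with a fibration of Atiyah--Hitchin metrics \cite{AH} bubbling off. We prove this in the following form. With $t$ the distance from the singular orbit, write
\begin{equation}\label{eq:AB}
g_\ell=dt^2+\tfrac14\sum_{i=1}^3\left(A_i^2\,(e_i-e_i')^2+B_i^2\,(e_i+e_i')^2\right).
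\end{equation}

\begin{mtheorem}\label{C}\hfill
\begin{enumerate}
\item As $\ell\to\infty$ the coefficients of $g_\ell$ converge, locally uniformly in $t$, to those of the AC metric on $M_{1,1}$.
\item As $\ell\to0$, locally uniformly in $t/\ell\in[0,\infty)$, the functions $B_1,A_2,B_3$ converge to $2$, and $A_1/\ell$, $B_2/\ell$, $A_3/\ell$ converge to the coefficients of the Atiyah--Hitchin metric on $\mathcal{O}_{\mathbb{P}^1}(-4)$ with asymptotic circle of length $2\pi$.
\item As $\ell\to0$, in a suitable radial coordinate $r$ and locally uniformly in $r>0$, we have $B_2/\ell\to1$, and the other coefficients of $g_\ell$ converge to those of the Stenzel metric on $T^*S^3/\{\pm1\}$.
\end{enumerate}
\end{mtheorem}

\subsection*{Plan of the paper}
An invariant torsion-free \gt--structure is described by three functions $a_1,a_2,a_3$. In Section \ref{s:ode} we observe that each difference $a_j-a_k$ satisfies a linear Sturm--Liouville equation with positive potential. We deduce that a solution is incomplete once one of the $a_i$ is both the largest and the fastest growing. In Section \ref{s:shoot} this criterion identifies the complete solutions on $M_{1,1}$ with those that leave a certain region through neither of its two exits, and a shooting argument shows that they exist. The model for this part is the analysis of the triaxial hyperk\"ahler equations in \cite{AH}.

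Section \ref{s:alc} establishes ALC asymptotics, adapting the study of ratios in \cite[\S6]{FHN}. In a suitable parametrisation the flow has a convex--concave Hamiltonian, and the classical monotonicity argument for such systems shows that $\ell$ determines the solution. Section \ref{s:collapse} treats the collapsed limit, and Section \ref{s:class} proves Theorem \ref{A}.

\section{Hitchin's flow without a circle symmetry}\label{s:ode}

\subsection{The fundamental ODE system}
We recall the set-up of \cite[\S3]{FHN}, which rests on \cite{Hit,SH,MS}. Let $G=\SU(2)^2$. We have $de_i=-e_j\wedge e_k$ and $de'_i=-e'_j\wedge e'_k$ for cyclic $(ijk)$, and the dual vector fields $E_i,E_i'$ have period $4\pi$. From now on $\{i,j,k\}=\{1,2,3\}$.

Consider a $G$--invariant torsion-free \gt--structure of cohomogeneity one. Let $t$ be arc length along a normal geodesic, and denote $d/dt$ by a dot. After a right translation, and possibly a change of sign, its pull-back to the product of $G$ with an interval is
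\[
\varphi=p\,e_{123}+q\,e'_{123}+d\Big(\sum_i a_i(t)\,e_i\wedge e_i'\Big),\qquad p,q\in\R,\quad\dot a_i>0 .
\]
Put $x_i=\dot a_j\dot a_k$ and
\begin{gather*}
P_i=(a_j+a_k)^2-(a_i+p)(a_i-q),\qquad Q_i=(a_i-p)(a_i+q)-(a_j-a_k)^2,\\
F=P_iQ_i-(p+q)^2a_i^2 .
\end{gather*}
The quartic $F$ does not depend on $i$; it is called $-\Lambda$ in \cite{FHN}. The equations are
\begin{equation}\label{eq:t}
\dot a_i=\sqrt{\frac{x_jx_k}{x_i}},\qquad \dot x_i=\frac{\partial_iF}{2\sqrt F},\qquad F=4x_1x_2x_3 .
\end{equation}
The metric is $dt^2+g_1+g_2+g_3$, where
\begin{equation}\label{eq:metric}
x_i\,g_i=(a_ja_k-pa_i)\,e_i^2+(a_ja_k+qa_i)\,e_i'^2+(a_i^2-a_j^2-a_k^2-pq)\,e_ie_i' .
\end{equation}
Hence $\det g_i=\dot a_i^2$. The lengths $A_i=|E_i-E_i'|$ and $B_i=|E_i+E_i'|$ satisfy $x_iA_i^2=P_i$ and $x_iB_i^2=Q_i$. By a \emph{solution} we mean one with $x_i>0$ and positive definite metric, so that $P_i,Q_i,F>0$.

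The volume of the orbits is proportional to $\sqrt F$. By Ricci-flatness their mean curvature $l=\frac{d}{dt}\log\sqrt F$ satisfies $\dot l\le-l^2/6$. It follows that $F$ cannot become unbounded in finite forward time. It also follows that $F$ is nondecreasing on any forward complete solution.

We mostly use the parameter $\tau$ defined by $d\tau=\frac12\sqrt F\,dt$, and denote $d/d\tau$ by a prime. Then \eqref{eq:t} becomes
\begin{equation}\label{eq:tau}
a_i'=\frac1{x_i},\qquad x_i'=\partial_i\log F,\qquad F=4x_1x_2x_3 .
\end{equation}

\begin{lemma}\label{l:pair}
Let $D=a_j-a_k$, $W=x_k-x_j$ and $s=a_j+a_k$. Then
\[
D'=\frac{W}{x_jx_k},\qquad W'=\frac{4DP_i}{F},\qquad (x_j+x_k)'=\frac{4sQ_i}{F}.
\]
Either $D\equiv W\equiv0$, or $D$ and $W$ have no common zero and $DW$ is strictly increasing. If $D,W>0$ at some time then both increase from that time on.
\end{lemma}

\begin{proof}
We have $\partial_jF=2sQ_i-2DP_i$ and $\partial_kF=2sQ_i+2DP_i$, which gives the equations. The first two form a linear system for $(D,W)$ with positive coefficients, and $(DW)'=W^2/(x_jx_k)+4D^2P_i/F$.
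\end{proof}

\subsection{A criterion for incompleteness}

\begin{prop}\label{p:inc}
Let $p,q$ be arbitrary. If $a_i>\max(a_j,a_k)$ and $x_i<\min(x_j,x_k)$ at some time, then the solution is not forward complete.
\end{prop}

\begin{proof}
Take $i=1$ and suppose that the solution is forward complete. By Lemma \ref{l:pair} the hypotheses persist, and $x_3-x_2$ either vanishes identically or has at most one zero. After relabelling we therefore have $x_1<x_2\le x_3$ at all late times. Thus $\dot a_1>\dot a_2\ge\dot a_3$, and $-C\le a_3\le a_2+C$ for some constant $C$.

Write $D=a_1-a_2$, $W=x_2-x_1$, $s=a_1+a_2$, $P=P_3$ and $Q=Q_3$. Since $\dot a_1^3\ge\frac12\sqrt F$ is bounded below, $a_1\to\infty$. Since $D^2+Q=(a_3-p)(a_3+q)$, the function $a_2$ cannot be bounded. So $a_2\to\infty$, and after increasing $C$ we have
\[
D\le a_2+C,\qquad \sqrt Q\le a_2+C,\qquad P\ge\left(\tfrac34-o(1)\right)s^2,\qquad s\ge 2a_2 .
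\]

Consider $J=DW/x_2$, which satisfies $0<J<D$. Lemma \ref{l:pair} and $x_2=x_1+W$ give
\[
\frac{d\log J}{da_2}=\frac{W}{Dx_1}+\frac{4DPx_1}{FW}-\frac{2(sQ-DP)}{F}\ \ge\ \frac4{\sqrt Q}-\frac{2(sQ-DP)}{F},
\]
where we used the inequality of arithmetic and geometric means and $F\le PQ$. At times when $sQ\le DP$ the right-hand side is at least $4/(a_2+C)$. At times when $sQ>DP$ we have $PQ>DP^2/s\ge cs^3$ with $c>0$, because $D$ increases. Then $F=(1-o(1))PQ$, and so
\[
\frac{2sQ}{F}\le(2+o(1))\frac sP\le\frac{4/3+o(1)}{a_2}.
\]
In both cases $d\log J/da_2\ge2/a_2$ at late times. Hence $J$ grows at least like $a_2^2$, contradicting $J<a_2+C$.
\end{proof}

\section{Complete solutions on $M_{1,1}$}\label{s:shoot}

\subsection{Local solutions}
The manifold $M_{1,1}$ has as singular stabiliser the circle generated by $E_3-E_3'$. Its principal stabiliser is the group $\Z_4$ generated by $\exp\pi(E_3-E_3')$. In Sections \ref{s:shoot}--\ref{s:collapse} we take $q=-p=1$ and put
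\[
L_0=a_1+a_2+a_3-1,\qquad L_i=a_j+a_k-a_i+1,\qquad y_\mu=1/L_\mu .
\]
Then $F=L_0L_1L_2L_3$, the metric has the form \eqref{eq:AB} with
\[
A_i^2=L_0L_i/x_i,\qquad B_i^2=L_jL_k/x_i,
\]
and \eqref{eq:tau} reads
\begin{equation}\label{eq:L}
a_i'=1/x_i,\qquad x_i'=y_0-y_i+y_j+y_k .
\end{equation}

By \cite[Propositions 4.1 and 4.5(iii)]{FHN}, for all $\alpha\in(-1,1)$ and $\beta>0$ there is a solution that closes smoothly on the singular orbit of $M_{1,1}$ at $t=\tau=0$, with
\[
a_1=\alpha+\beta t+O(t^2),\qquad a_2=-\alpha+\beta t+O(t^2),\qquad a_3=1+O(t^2).
\]
It has all $L_\mu>0$ for $t>0$, and $(x_1,x_2,x_3)=(0,0,\beta^2)$ at $t=0$.

We recall how it is obtained. Put $u_1=a_1-\alpha$, $u_2=a_2+\alpha$ and $u_3=a_3-1$, and write
\[
(x_1,x_2,x_3)=(tX_1,\,tX_2,\,\beta^2+t^2X_3),\qquad (u_1,u_2,u_3)=(tY_1,\,tY_2,\,t^2Y_3).
\]
Up to smooth terms divisible by $t$, the system \eqref{eq:t} becomes
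\begin{equation}\label{eq:ivp}
\begin{gathered}
t\dot X_1=c-X_1,\qquad t\dot X_2=c-X_2,\qquad t\dot X_3=H(Y)-2X_3,\\
t\dot Y_1=\beta\sqrt{X_2/X_1}-Y_1,\qquad t\dot Y_2=\beta\sqrt{X_1/X_2}-Y_2,\\
t\dot Y_3=\sqrt{X_1X_2}/\beta-2Y_3,
\end{gathered}
\end{equation}
where $c^2=L_1L_2|_{t=0}$ and $H$ is smooth for $Y_1+Y_2>0$. The right-hand side has a unique zero, at which its linearisation is triangular with eigenvalues $-1$ and $-2$. By \cite[Theorem 4.3]{FHN} there is a unique smooth solution, and it depends continuously on the parameters.

Exchanging the indices $1$ and $2$ is a right translation and changes the sign of $\alpha$. We therefore take $(\alpha,\beta)\in\cP=[0,1)\times(0,\infty)$. If $\alpha=0$ then $a_1\equiv a_2$. If $\alpha>0$ then Lemma \ref{l:pair} gives
\begin{equation}\label{eq:12}
a_1-a_2>2\alpha,\qquad x_1<x_2\qquad\text{for all }t>0 .
\end{equation}

\subsection{Shooting}
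Put $\epsilon=1-\alpha$, $v=a_3-a_1$ and $z=x_3-x_1$. Then $v(0)=\epsilon$, $z(0)=\beta^2$ and
\begin{equation}\label{eq:vz}
v'=-\frac{z}{x_1x_3},\qquad z'=-2(y_3-y_1)=-\frac{4v}{L_1L_3}.
\end{equation}
Let $\cP_+\subset\cP$ be the set of parameters for which $v<0<z$ at some time, and $\cP_-$ the set for which $z<0<v$ at some time. These sets are open. They are disjoint, because $vz$ is strictly decreasing. The closed set $\cS=\cP\setminus(\cP_+\cup\cP_-)$ consists of the solutions on which $v$ and $z$ are always positive, and hence decreasing.

\begin{prop}\label{p:complete}
A solution cannot cease to exist at finite $\tau$ while $v,z\ge0$. The solutions in $\cS$ are complete, and along them $a_i,x_i=O(\tau)$ and $a_i\to\infty$. If $\alpha>0$ and $(\alpha,\beta)\notin\cS$, then the solution is incomplete.
\end{prop}

\begin{proof}
While $v,z\ge0$ we have $x_1\le x_2,x_3$. So $L_0,L_2,L_3$ increase, and $L_1=L_3+2v\ge L_3$. Moreover $x_1'=y_0+y_2+(y_3-y_1)>0$. Away from $\tau=0$ all the $L_\mu$ and $x_i$ are therefore bounded below, and the right-hand sides of \eqref{eq:L} are bounded. This proves the first claim.

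On $\cS$ it also shows that $\tau$ ranges over $(0,\infty)$ and that $a_i,x_i=O(\tau)$. Hence $a_i=\int d\tau/x_i\to\infty$. Since $F$ is bounded on bounded intervals of $t$, also $t\to\infty$.

If $\alpha>0$, then by \eqref{eq:12} Proposition \ref{p:inc} applies with $i=1$ on $\cP_+$ and with $i=3$ on $\cP_-$.
\end{proof}

\begin{lemma}\label{l:beta}
If $\beta^2\ge20\epsilon$ then $(\alpha,\beta)\in\cP_+$, and if $\beta^2\le\epsilon/20$ then $(\alpha,\beta)\in\cP_-$. On $\cS$ we have $x_2\ge\epsilon/108$ at the time when $u_1=\epsilon/4$.
\end{lemma}

\begin{proof}
We work on the initial interval where $v,z>0$, and write $u=u_1$. By Proposition \ref{p:complete}, either $u\to\infty$ on this interval, or it ends at a zero of $v$ or of $z$. On it $0<u_2,u_3\le u$ and $v=\epsilon-u+u_3>0$. Consequently
\begin{equation}\label{eq:Lbounds}
\begin{gathered}
u\le L_0\le3u,\qquad u_2\le L_3\le2u,\\
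\epsilon\le L_1\le2\epsilon+u,\qquad \max(2,1+u)\le L_2\le4+2u .
\end{gathered}
\end{equation}

Suppose that $\beta^2\ge20\epsilon$. For $u\le2\epsilon$ we have $F\le768\epsilon^3$. Since $(x_1+x_3)'=2(y_0+y_2)>0$, we also have $x_3>\beta^2/2$. Therefore
\[
(x_1/x_3)^2\le F/(4x_3^3)\le1536\,\epsilon^3/\beta^6<\tfrac14 .
\]
So $z>\beta^2/4$ and $u_3<u/2$. Then $v$ vanishes before $u$ reaches $2\epsilon$, and $(\alpha,\beta)\in\cP_+$.

Now let $\beta$ be arbitrary. For $u\le\epsilon/4$ we have $v\ge3\epsilon/4$, $y_1\le y_3/2$ and $y_0\le y_3$. Thus
\[
-z'\ge y_3,\qquad x_1'\ge y_3/2,\qquad x_2'\le3y_3 .
\]
Integrating gives $x_1\le x_2\le3(\beta^2-z)$, so that $x_2,x_3\le3\beta^2$. It also gives $x_2\le6x_1$, so that $u_2\ge u/6$. If the interval contains the time when $u=\epsilon/4$, then at that time \eqref{eq:Lbounds} yields
\[
\epsilon^3/48\le F=4x_1x_2x_3\le12\beta^2x_2^2\le108\beta^6 .
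\]
This is impossible if $\beta^2\le\epsilon/20$, so in that case $z$ vanishes first. On $\cS$ we have $\beta^2<20\epsilon$, and the same inequality gives the bound on $x_2$.
\end{proof}

Since $\cP_+$ and $\cP_-$ are disjoint and open, $\cS$ meets every line $\{\alpha=\text{const}\}$. Moreover $\cS\cap\{\alpha\le\alpha_1\}$ is compact for each $\alpha_1<1$.

For $\alpha=0$, \cite[Theorem 7.1]{FHN} provides a value $\beta_{\rm ac}$ with the following properties. The solution is incomplete for $\beta<\beta_{\rm ac}$, it is AC for $\beta=\beta_{\rm ac}$, and it is ALC with $a_3/a_1\to0$ for $\beta>\beta_{\rm ac}$. Therefore
\begin{equation}\label{eq:ac}
\cS\cap\{\alpha=0\}=\{(0,\beta_{\rm ac})\}.
\end{equation}

\section{ALC asymptotics and uniqueness}\label{s:alc}

For solutions in $\cS$ put $a=\frac12(a_1+a_3)$, $x=\frac12(x_1+x_3)$ and $b=a_2+1$. Then
\[
L_0=2a+b-2,\qquad L_2=2a-b+2,\qquad L_1=b+v,\qquad L_3=b-v .
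\]
In terms of
\[
\cE_1=\frac{(b-2)^2}{L_0L_2},\qquad \cE_2=\frac{2b(b-2)}{L_0L_2},\qquad \zeta=\frac{z^2}{4x_1x_3},\qquad \vartheta=\frac{v^2}{L_1L_3},
\]
the system \eqref{eq:L} gives
\begin{equation}\label{eq:ab}
xa'=1+\zeta,\qquad ax'=1+\cE_1,\qquad x_2b'=1,\qquad bx_2'=2+2\vartheta-\cE_2 .
\end{equation}

\subsection{ALC asymptotics}

\begin{prop}\label{p:alc}
Let $(\alpha,\beta)\in\cS$ with $\alpha>0$. There is $\ell\in(0,\infty)$ such that, as $t\to\infty$,
\[
a=\tfrac1{18}t^3\left(1+O(t^{-1})\right),\qquad b=\tfrac16\ell t^2\left(1+O(t^{-1})\right).
\]
The $n$th derivatives of the error terms are $O(t^{-1-n})$. The functions $v$ and $z$ decay exponentially in $t$, together with all their derivatives.
\end{prop}

\begin{proof}
We know that $a,b\to\infty$ and $a=O(\tau)$. Since $x'\ge1/a$, also $x\to\infty$. As $v$ and $z$ are bounded, $\zeta,\vartheta\to0$.

\emph{Step 1: $b/a\to0$.} Let $h_i=(a_i+1)x_i$ and $h=\frac12(h_1+h_3)$. From \eqref{eq:L},
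\[
h_2'=3+2\vartheta+b(y_0-y_2),\qquad h'=1-\vartheta+(a+1)(y_0+y_2).
\]
Subtracting gives
\[
(h_2-h)'=3\vartheta+(a-a_2)(3y_2-y_0).
\]
Once $b\ge2$ we have $y_0\le y_2$, so by \eqref{eq:12} the right-hand side is at least $4\alpha y_2\ge c/\tau$ for some $c>0$. Hence $h_2>h$ eventually. The ratio $\Pi=b^2/\big((a_1+1)(a_3+1)\big)$ is less than $1$ and satisfies
\begin{equation}\label{eq:Pi}
(\log\Pi)'=\frac2{h_2}-\frac1{h_1}-\frac1{h_3}\le\frac2{h_2}-\frac2h .
\end{equation}
So $\Pi$ eventually decreases, and $b/a$ converges to some $\xi\in[0,1)$. It follows that
\[
h_2'\to3-\frac{2\xi^2}{4-\xi^2},\qquad h'\to1+\frac4{4-\xi^2}.
\]
The first limit exceeds the second by $4(1-\xi^2)/(4-\xi^2)>0$. By \eqref{eq:Pi}, eventually $(\log\Pi)'\le-c/\tau$ for some $c>0$. Thus $\xi=0$.

\emph{Step 2: leading terms.} By \eqref{eq:ab} the vector $U=(ax/\tau,\ bx_2/\tau,\ x/a,\ b^2/x_2)$ satisfies
\begin{equation}\label{eq:U}
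\begin{aligned}
\tau U_1'&=2-U_1+\cE_1+\zeta,&\qquad \tau U_3'&=(\cE_1-\zeta)\,U_3/U_1,\\
\tau U_2'&=3-U_2-\cE_2+2\vartheta,& \tau U_4'&=(\cE_2-2\vartheta)\,U_4/U_2 .
\end{aligned}
\end{equation}
By Step 1, $\cE_1,\cE_2\to0$, so $U_1\to2$ and $U_2\to3$. Then \eqref{eq:ab} shows that $a$ and $x$ are $\tau^{1/2+o(1)}$ and that $b=\tau^{1/3+o(1)}$. So $\cE_1,\cE_2,\zeta,\vartheta$ are $O(\tau^{-1/4})$, and $U_3,U_4$ have finite positive limits. The constraint $L_0L_1L_2L_3=4x_1x_2x_3$ shows that these limits are $\ell$ and $\ell^2$ for some $\ell>0$. Now
\begin{equation}\label{eq:invert}
a^2=\tau U_1/U_3,\qquad x^2=\tau U_1U_3,\qquad b^3=\tau U_2U_4,\qquad x_2=b^2/U_4 .
\end{equation}
Hence the four error terms are $O(\tau^{-1/3})$, and \eqref{eq:U} gives
\[
U=(2,3,\ell,\ell^2)+O(\tau^{-1/3}).
\]
Integrating $dt=(x_1x_2x_3)^{-1/2}d\tau$ yields $t=(648\tau/\ell)^{1/6}+O(1)$. This proves the expansions of $a$ and $b$, and shows that $B_2\to\ell$.

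\emph{Step 3: decay and derivatives.} By \eqref{eq:vz},
\[
-\frac{d}{dt}(vz)=\sqrt{x_1x_2x_3}\left(\frac{z^2}{x_1x_3}+\frac{4v^2}{L_1L_3}\right)\ge\frac{4vz}{B_2}.
\]
So $vz$ decays exponentially. Integrate the equality over $[t,t+1]$. The coefficients of $v^2$ and $z^2$ are comparable to powers of $t$, and $v$ and $z$ are monotone, so each decays exponentially.

By \eqref{eq:invert}, near the limit of $U$,
\begin{equation}\label{eq:E}
\cE_1\text{ and }\cE_2\text{ are }\tau^{-1/3}\text{ times smooth functions of }(U,\tau^{-1/3}).
\end{equation}
Differentiating \eqref{eq:vz} and \eqref{eq:U} repeatedly now shows that all derivatives of $v$ and $z$ decay exponentially, and that $(\tau\partial_\tau)^nU=O(\tau^{-1/3})$ for $n\ge1$. The remaining estimates follow.
\end{proof}

Thus $g$ is asymptotic with rate $-1$ to
\[
dt^2+t^2\Big(\tfrac16\big(e_1^2+e_1'^2+e_3^2+e_3'^2\big)+\tfrac19(e_2-e_2')^2\Big)+\tfrac14\ell^2(e_2+e_2')^2 .
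\]
This is the ALC model over the conifold, with fibres generated by $E_2+E_2'$. The generator of the principal stabiliser $\Z_4$ reverses $E_2+E_2'$, and its square is $\exp2\pi(E_2+E_2')$. So the end is dihedral, and its circles have length $2\pi\ell$.

\subsection{Uniqueness}

\begin{prop}\label{p:unique}
The function $\ell$ is injective on $\cS\cap\{\alpha>0\}$.
\end{prop}

\begin{proof}
Take two solutions with the same $\ell$, and distinguish the second by a tilde. Let $\Delta$ denote the difference of corresponding quantities at the same value of $\tau$, and put $\Phi=\sum_i\Delta a_i\,\Delta x_i$. At $\tau=0$ we have $\Delta x_1=\Delta x_2=\Delta a_3=0$, so $\Phi(0)=0$. The $L_\mu$ are affine functions of the $a_i$, so \eqref{eq:L} gives
\[
\Phi'=-\sum_{i=1}^3\frac{(\Delta x_i)^2}{x_i\tilde x_i}-\sum_{\mu=0}^3\frac{(\Delta L_\mu)^2}{L_\mu\tilde L_\mu}\le0 .
\]

Since the two values of $\ell$ agree, $\Delta U=O(\tau^{-1/3})$. By \eqref{eq:U}, \eqref{eq:E} and the exponential decay of $\zeta$ and $\vartheta$,
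\[
(\tau\Delta U_1)',\quad(\tau\Delta U_2)',\quad\tau\Delta U_3',\quad\tau\Delta U_4'\quad\text{are }O(\tau^{-2/3}).
\]
Hence $\Delta U=O(\tau^{-2/3})$. Now \eqref{eq:invert} gives
\[
\Phi=2\Delta a\,\Delta x+\Delta b\,\Delta x_2+\tfrac12\Delta v\,\Delta z=O(\tau^{-1/3}).
\]
So $\Phi$ is monotone and vanishes at both ends. Thus $\Phi'\equiv0$, and the solutions coincide.
\end{proof}

\subsection{The range of $\ell$}
Set $\ell=\infty$ at $(0,\beta_{\rm ac})$. Then $\ell=\lim_{t\to\infty}B_2$ on all of $\cS$. From \eqref{eq:L} and $B_2^2=L_1L_3/x_2$ we find
\begin{equation}\label{eq:B2}
(\log B_2^2)'=\frac{2(b-2)}{L_0L_2}\,b'-\frac{2v}{L_1L_3}\,v' .
\end{equation}
So $B_2$ increases once $b\ge2$, which bounds $\ell$ from below. For an upper bound we use $\kappa=b^2/x_2$, which satisfies $\kappa\ge B_2^2$.

\begin{lemma}\label{l:upper}
Let $m>0$. Suppose that at some time a solution in $\cS$ satisfies
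\[
b^3<\tfrac32m^3(a_1+1)^2\qquad\text{and}\qquad \kappa\,\exp\big(3m^3/\max(b,2)\big)<m^2 .
\]
Then $\kappa<m^2$ at all later times, and hence $\ell\le m$.
\end{lemma}

\begin{proof}
The constraint gives
\begin{equation}\label{eq:x1}
x_1^2\le x_1x_3=\tfrac14B_2^2L_0L_2\le\kappa a^2\le\kappa(a_1+1)^2 .
\end{equation}
So as long as $\kappa\le m^2$,
\[
\frac{d}{db}(a_1+1)^2=2(a_1+1)\frac{x_2}{x_1}\ge\frac{2b^2}{m^3},
\]
and the first hypothesis persists. By \eqref{eq:ab}, $d\log\kappa/db\le2(b-2)/(L_0L_2)$. This is nonpositive for $b\le2$. For $b\ge2$ we have $L_0,L_2\ge a_1+1$, so it is at most $3m^3/b^2$. Integrating, the second hypothesis shows that $\kappa$ never reaches $m^2$.
\end{proof}

At the time when $u_1=\epsilon/4$ we have $b=\epsilon+u_2\le5\epsilon/4$, and so $\kappa<170\epsilon$ by Lemma \ref{l:beta}. For small $\epsilon$, Lemma \ref{l:upper} therefore applies at that time with $m^2=400\epsilon$. It gives
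\begin{equation}\label{eq:small}
\kappa<400\epsilon\ \text{ whenever }u_1\ge\epsilon/4,\qquad \ell^2\le400\epsilon .
\end{equation}

\begin{prop}\label{p:homeo}
The map $\ell\colon\cS\to(0,\infty]$ is a homeomorphism, and $\ell\to0$ if and only if $\alpha\to1$.
\end{prop}

\begin{proof}
The function $\ell$ is lower semicontinuous, since it is the supremum of $B_2$ over the times at which $b>2$. If $\ell<m<\infty$, then by Proposition \ref{p:alc} the hypotheses of Lemma \ref{l:upper} hold at all late times. They are open conditions, so $\ell$ is also upper semicontinuous. It is injective by Proposition \ref{p:unique} and \eqref{eq:ac}.

Fix $\alpha_1<1$, and consider a rectangle $[0,\alpha_1]\times[\beta_-,\beta_+]$ with bottom side in $\cP_-$ and top side in $\cP_+$; Lemma \ref{l:beta} provides one. Its intersection with $\cS$ is compact and meets every path from the bottom to the top. By a standard fact of plane topology, this intersection contains a connected set that meets both vertical sides. On that set $\ell$ takes the value $\infty$ and, if $\alpha_1$ is close to $1$, a value at most $20\sqrt{1-\alpha_1}$. Letting $\alpha_1\to1$ shows that $\ell$ is surjective.

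Finally, the compactness of $\cS\cap\{\alpha\le\alpha_1\}$ and \eqref{eq:small} prove the last claim, and show that $\ell$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and Theorem \ref{C}(1)]
Let $g_\ell$ be the metric given by the point of $\cS$ with parameter $\ell$. Completeness, the asymptotics, continuity in $\ell$ and the limit $\ell\to\infty$ follow from Propositions \ref{p:complete}, \ref{p:alc} and \ref{p:homeo}.

If the holonomy were a proper subgroup of \gt, there would be a parallel vector field \cite{Bry}. The de Rham decomposition would be $\R^n\times M'$ with $n\ge1$, and $G$ would act transitively on $M'$. By Bochner's theorem $M'$ would then be a point. This is absurd, since $M_{1,1}$ retracts onto $S^2\times S^3$.

A homothety with factor $c$ between two of the metrics pulls back one $3$-form to $\pm c^3$ times the other. The class $[\varphi]\in H^3(M_{1,1};\R)\cong\R$ is nonzero and independent of $\ell$, so $c=1$. Large balls have volume asymptotic to a universal multiple of $\ell R^6$, so the two values of $\ell$ agree.
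\end{proof}

\section{The collapsed limit}\label{s:collapse}

We now let $\epsilon\to0$ along $\cS$. Constants $c,C>0$ are independent of $\epsilon$.

\subsection{The Atiyah--Hitchin bubble}
Divide $u_i,x_i,L_0,L_1,L_3$ by $\epsilon$, divide $t$ and $\beta$ by $\sqrt\epsilon$, and divide $\tau$ by $\epsilon^2$. In this subsection the same letters denote the rescaled quantities. They satisfy \eqref{eq:t}, with $u_i$ in place of $a_i$ and $F=L_0L_1L_2L_3$, where
\begin{gather*}
L_0=u_1+u_2+u_3,\qquad L_1=2-u_1+u_2+u_3,\qquad L_3=u_1+u_2-u_3,\\
L_2=4+\epsilon(u_1-u_2+u_3-2).
\end{gather*}
The singular initial value problem keeps the form \eqref{eq:ivp} and is smooth in $(\epsilon,\beta)$ up to $\epsilon=0$. Its solutions therefore depend continuously on these parameters. At $\epsilon=0$ they satisfy \eqref{eq:L} with $y_2$ replaced by $0$.

\begin{lemma}\label{l:AH}
The rescaled solutions converge to the solution with $\epsilon=0$ and $\beta^2=2$. It satisfies $(x_1,x_2,x_3)=(L_3,L_0,L_1)$.
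\end{lemma}

\begin{proof}
For any solution with $\epsilon=0$ put $\rho_1=L_3/x_1$, $\rho_2=L_0/x_2$ and $\rho_3=L_1/x_3$. Then $\rho_1\rho_2\rho_3=1$. At $t=0$ we have $\rho_1=\rho_2=\beta/\sqrt2$ and $\rho_3=2/\beta^2$. Direct differentiation gives
\begin{equation}\label{eq:rho}
\begin{aligned}
\big(\log(\rho_1/\rho_2)\big)'&=y_3(y_1-2y_0)(\rho_1-\rho_2)+y_1(y_0+y_3)(\rho_2-\rho_3),\\
\big(\log(\rho_2/\rho_3)\big)'&=y_3(y_0+y_1)(\rho_1-\rho_2)+y_1(y_3-2y_0)(\rho_2-\rho_3).
\end{aligned}
\end{equation}

Suppose that $\beta^2>2$. For small $t$ we have $\rho_2>\rho_3$ and $y_1<2y_0$, so $\rho_1/\rho_2$ increases wherever it is at most $1$. Since it starts at $1$, we get $\rho_1>\rho_2>\rho_3$ for small $t>0$. These inequalities persist, because \eqref{eq:rho} can be read as a linear system for the two logarithms with positive off-diagonal coefficients. In the same way $\rho_1<\rho_2<\rho_3$ if $\beta^2<2$. By continuity in $\beta$, all $\rho_i\equiv1$ if $\beta^2=2$.

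By Lemma \ref{l:beta}, every sequence of rescaled solutions has a subsequence converging to a solution with $\epsilon=0$. The limit satisfies $0\le L_1-L_3\le2$, $0\le x_3-x_1\le20$ and $x_1\le x_2$. As in Proposition \ref{p:complete}, it exists for all $\tau$, with $u_i\to\infty$ and $u_i=O(\tau)$. Hence $L_3\to\infty$, and $x_1\to\infty$ because $x_1'\ge y_0$. It follows that $\rho_1/\rho_3\to1$.

On the other hand, adding the equations \eqref{eq:rho} gives
\[
\big(\log(\rho_1/\rho_3)\big)'=y_3(2y_1-y_0)(\rho_1-\rho_2)+y_1(2y_3-y_0)(\rho_2-\rho_3),
\]
and both coefficients are positive once $u_1>1$. If $\beta^2\ne2$, then $|\log(\rho_1/\rho_3)|$ is positive and eventually increasing. This is a contradiction, so every limit has $\beta^2=2$.
\end{proof}

The original coefficients $B_1^2,A_2^2,B_3^2$ thus converge to $4\rho_i=4$. The original coefficients $(A_1,-B_2,A_3)$, divided by $\sqrt\epsilon$, converge to $(f_1,f_2,f_3)=(\dot u_1,-\dot u_2,\dot u_3)$. Differentiating $(x_1,x_2,x_3)=(L_3,L_0,L_1)$ gives
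\[
\tfrac{d}{dt}(f_jf_k)=f_j+f_k-f_i,\qquad f_3(0)=0,\qquad f_1(0)=-f_2(0)=\sqrt2 .
\]
These are the equations and the initial conditions at the bolt for the Atiyah--Hitchin metric $dt^2+\sum f_i^2\sigma_i^2$ on $\mathcal{O}_{\mathbb{P}^1}(-4)$ \cite{AH}. Here the $\sigma_i$ are the left-invariant forms on the copy of $\SU(2)$ generated by $E_1-E_1'$, $E_2+E_2'$ and $E_3-E_3'$.

\subsection{Collapse to the Stenzel metric}
We return to the unscaled variables and write $u=u_1$.

\begin{proof}[Proof of Theorem \ref{C}(2) and (3)]
For $u\ge\epsilon/4$, the estimates \eqref{eq:Lbounds}, \eqref{eq:x1} and \eqref{eq:small} give
\[
\frac{d(b^3)}{du}=3\kappa x_1\le C\epsilon^{3/2}(u^{1/2}+u).
\]
Hence
\begin{equation}\label{eq:b}
b^3\le C\epsilon^{3/2}(u^{3/2}+u^2).
\end{equation}
Since $L_0L_2\ge u(1+u)$, it follows that $L_0L_2\ge cb^2/\epsilon$ and $L_0L_2\ge cb^3/\epsilon^{3/2}$. So $|b-2|/(L_0L_2)\le C\epsilon/b^2$. Integrating \eqref{eq:B2} out to infinity and using $v\le\epsilon$, we obtain
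\begin{equation}\label{eq:close}
\big|\log(B_2^2/\ell^2)\big|\le C\epsilon/b\qquad\text{whenever }b\ge2\epsilon .
\end{equation}
The limit of $b/\epsilon$ in Lemma \ref{l:AH} is unbounded. So \eqref{eq:close} shows that $\ell/\sqrt\epsilon$ converges to $\lim_{t\to\infty}|f_2|\in(0,\infty)$. With the previous subsection this proves (2).

Define $r>0$ by $a_1=\cosh r$, and let $r$ range over a compact set. Then $b\to0$ by \eqref{eq:b}. Also $b/\epsilon\to\infty$, by Lemma \ref{l:AH} and the monotonicity of $b$. So $B_2^2/\ell^2$ and $\kappa/\ell^2$ tend to $1$ by \eqref{eq:close}. The identity in \eqref{eq:x1} and the bound $z\le20\epsilon=O(\ell^2)$ now show that $x_1/\ell$ and $x_3/\ell$ tend to $\sinh r$.

Integrate $d(b^3)/da_1=3\kappa x_1$, using \eqref{eq:b} to control the contribution from small $u$. This gives
\[
b/\ell\to\lambda(r),\qquad \lambda^3=3\int_0^r\sinh^2s\,ds=\tfrac34(\sinh2r-2r).
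\]
Hence $x_2\to\lambda^2$ and $\dot a_1\to\lambda$. Substituting in \eqref{eq:AB}, we find that $g_\ell$ converges to
\[
\frac{\sinh^2r}{\lambda^2}\big(dr^2+(e_2-e_2')^2\big)+\frac\lambda2\sum_{i=1,3}\Big(\tanh\tfrac r2\,(e_i-e_i')^2+\coth\tfrac r2\,(e_i+e_i')^2\Big).
\]
This is the Stenzel metric \cite{CdlO,St}. Its zero section is the quotient of $G$ by the copy of $\SU(2)$ introduced above. That subgroup contains the principal stabiliser $\Z_4$, whose generator acts as $-1$ on the fibres of $T^*S^3$.
\end{proof}

\section{The classification}\label{s:class}

Let $(M,g)$ be as in Theorem \ref{A}. We may assume that the group $G$ is connected and acts almost effectively, and that $G=G'\times T$ with $G'$ simply connected and semisimple and $T$ a torus. It preserves $\varphi$, since the parallel $3$-forms form a line. By Bochner's theorem $M$ is noncompact, and by the splitting theorem $M/G=[0,\infty)$. So $M=G\times_KV$, where $K$ acts transitively on the unit sphere $S(V)$ with stabiliser $K_0$. The singular orbit $\Sigma=G/K$ is simply connected. Hence $K$ is connected and $\dim V\ge2$.

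\subsection{Reduction to $\SU(2)^2$}
The possible principal orbits are discussed in \cite[\S3]{CS}. We give a direct argument adapted to our hypotheses.

\begin{lemma}
The group $G'$ is transitive on the principal orbits.
\end{lemma}

\begin{proof}
Since $\Sigma$ is simply connected, $G'$ is transitive on $\Sigma$ and $K'=K\cap G'$ is connected. Suppose that $K'$ is not transitive on $S(V)$. Then $S(V)$ fibres, with connected fibres, over the torus $S(V)/K'$ of positive dimension. So $\dim V=2$, and $K'$ acts trivially on $V$.

Let $\nu_1,\nu_2$ be an oriented orthonormal basis of $V$, and let $\nu_3=\nu_1\times\nu_2$. The tangent space of $\Sigma$ is $\R\nu_3\oplus H$ with $H$ coassociative. Orient $H$ so that the forms $\omega_i=(\nu_i\lrcorner\varphi)|_H$ span the self-dual $2$-forms. The group $K'$ acts on $H$ almost faithfully, through the $\SU(2)$ that fixes the $\omega_i$. As $\dim G'=5+\dim K'$ and $G'$ is semisimple, $(G',K')$ is either $(\SU(3),\SU(2))$ or $(\SU(2)^2,\U(1))$.

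The vector $\nu_3$ is $K$--invariant, so it is dual to a $G$--invariant $1$-form $\eta$ on $\Sigma$, and $\varphi|_\Sigma=\eta\wedge\omega_3$. The form $d\eta$ is nonzero because $b_1(\Sigma)=0$. It lies in $\Lambda^2H^*$ because $K'$ fixes no nonzero vector of $H$. It is orthogonal to $\omega_1$ and $\omega_2$, which $K$ rotates. It is orthogonal to $\omega_3$ because $d\varphi=0$. So $d\eta$ is a nonzero $K'$--invariant anti-self-dual form. This is impossible if $K'=\SU(2)$.

If $K'=\U(1)$, its two weights on $H$ have the same absolute value. We may therefore assume that it is generated by $E_3+E_3'$. Then $d\eta$ is a multiple of $e_{12}-e'_{12}$. The $K'$--invariant $2$-forms on $H$ have the basis
\[
e_{12}-e'_{12},\qquad e_1\wedge e_1'+e_2\wedge e_2',\qquad e_1\wedge e_2'-e_2\wedge e_1',\qquad e_{12}+e_{12}',
\]
which is orthogonal for the wedge product. The first three have the same square, and the fourth has the opposite square. All self-dual forms are invariant, so the first three squares are positive. Thus $d\eta\wedge d\eta>0$, a contradiction.
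\end{proof}

We may now take $G=G'$. The Lie algebra $\mathfrak k_0$ embeds in $\mathfrak{su}(3)$, so $\dim G\in\{6,7,8,9,10,14\}$. Hence $G$ is simple, or it is one of $\SU(2)^2$, $\SU(2)^3$ and $\SU(3)\times\SU(2)^2$. In the last case $\mathfrak k_0=\mathfrak{su}(3)$ would be an ideal, which is excluded. If $G=\SU(2)^3$ then $\mathfrak k_0\cong\mathfrak{su}(2)$ projects isomorphically to one factor, and the other two factors are transitive on the principal orbits.

Cleyton and Swann \cite{CS} prove that the only complete metrics with holonomy \gt\ and cohomogeneity one under a compact simple group are the Bryant--Salamon metrics on $\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$. It remains to treat $G=\SU(2)^2$.

\subsection{Proof of Theorem \ref{A}}
Let $G=\SU(2)^2$. Then $K_0$ is finite, so $K$ finitely covers a sphere. Thus $K$ has rank one and dimension $1$ or $3$.

Pull $\varphi$ back to $G\times[0,\infty)$ along a normal geodesic starting on $\Sigma$, and put it in the form of Section \ref{s:ode}. The $a_i$ and $g_i$ are smooth up to $t=0$, where the kernel of $g_1+g_2+g_3$ is $\mathfrak k$. Since $K$ has rank one, each $g_i$ contributes at most one dimension to this kernel. It does so exactly when $\dot a_i(0)=0$.

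Suppose that $a_j\equiv a_k$ and that $K_0$ commutes with the circle generated by $E_i+E_i'$. Right translation by this circle then preserves $\varphi$ on $M\setminus\Sigma$, and it extends to the metric completion $M$. By \cite[Theorem 7.3]{FHN}, a complete simply connected $\SU(2)^2\times\U(1)$--invariant \gt--manifold is the Bryant--Salamon metric on $S^3\times\R^4$ or one of the metrics in (2) and (3). In this situation we are therefore done.

\subsubsection*{The case $\dim K=3$}
Here $K_0$ is trivial and all $x_i(0)=0$. So each product $(a_j-a_k)(x_k-x_j)$ vanishes at $t=0$. By Lemma \ref{l:pair}, it is positive for $t>0$ unless $a_j\equiv a_k$. If no two of the $a_i$ coincide, the largest $a_i$ therefore has the smallest $x_i$. This contradicts Proposition \ref{p:inc}. So two of them coincide, and we are done.

\subsubsection*{The case $\dim K=1$}
After permuting the indices, $\mathfrak k\subset\langle E_3,E_3'\rangle$ and $\dot a_1(0),\dot a_2(0)>0$. In particular $K_0$ commutes with the circle generated by $E_3+E_3'$. Since $\Sigma$ has codimension two, the volume of the orbits vanishes to exactly first order. So $\dot a_3=ct+O(t^2)$ with $c>0$. With $s=a_1+a_2$ and $D=a_1-a_2$, Lemma \ref{l:pair} takes the form
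\begin{equation}\label{eq:SL}
\dot a_3\,\tfrac{d}{dt}(\dot a_3\dot s)=B_3^2\,s,\qquad \dot a_3\,\tfrac{d}{dt}(\dot a_3\dot D)=A_3^2\,D .
\end{equation}
If $A_3$ or $B_3$ vanishes at $t=0$, then its square is $O(t^2)$. As $\dot s(0)>0$, the first equation forces $s(0)=0$ and $B_3(0)=c$. The second forces $A_3(0)D(0)=0$.

Suppose first that $A_3(0)\neq0$. Then $a_1(0)=a_2(0)=0$, and at $t=0$ formula \eqref{eq:metric} reads
\[
x_3g_3=-pa_3\,e_3^2+qa_3\,e_3'^2+(a_3^2-pq)\,e_3e_3' .
\]
This form is nonzero and positive semidefinite, so $a_3(0)\neq0$ and $pq\le0$. The mixed term is then positive, which means that $A_3(0)<B_3(0)=c$. Let $\mu(t)=\sup_{[0,t]}|\dot D|$, so that $|D(t)|\le t\mu(t)$. Integrating the second equation in \eqref{eq:SL} gives
\[
\mu(t)\le\big(A_3(0)^2/c^2+o(1)\big)\,\mu(t)\qquad\text{as }t\to0 .
\]
So $D$ vanishes for small $t$, and hence identically. Again we are done.

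Suppose finally that $A_3(0)=0$. Then $\mathfrak k=\R(E_3-E_3')$, and $\dot D(0)=0$ by \eqref{eq:SL}. At $t=0$ we have $P_3=F=0<Q_3$, that is,
\[
(a_3+p)(a_3-q)=0,\qquad (p+q)a_3=0,\qquad (a_3-p)(a_3+q)>D^2 .
\]
These conditions rule out $a_3(0)=0$. They give $a_3(0)=q=-p$ and $|D(0)|<2|q|$. For small $t>0$ the function $P_1+P_2=2(s+a_3-q)(a_3+q)$ is positive, and so is the factor $s+a_3-q$. Therefore $q>0$, and we rescale so that $q=1$.

Put $\alpha=a_1(0)=-a_2(0)\in(-1,1)$ and $\beta=\dot a_1(0)=\dot a_2(0)$. We may assume that $\alpha\ge0$. Since $y_0-y_3=-2u_3/(L_0L_3)$ is bounded, $\dot x_3=O(t)$. So our solution gives a smooth solution of \eqref{eq:ivp}, and it is the local solution with parameters $(\alpha,\beta)$. It has $A_3\sim2t$, so smoothness of $g$ forces $K_0=\Z_4$ and $M=M_{1,1}$.

If $\alpha=0$ then $a_1\equiv a_2$, and we are done as before. If $\alpha>0$ then $(\alpha,\beta)\in\cS$ by Proposition \ref{p:complete}, and $g$ is one of the metrics $g_\ell$. \qed

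\begin{thebibliography}{99}

\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Bog} O.~Bogoyavlenskaya, \emph{On a new family of complete Riemannian metrics on $S^3\times\R^4$ with holonomy group \gt}, Sib. Math. J. \textbf{54} (2013), 431--440.

\bibitem{BGGG} A.~Brandhuber, J.~Gomis, S.~Gubser and S.~Gukov, \emph{Gauge theory at large $N$ and new \gt\ holonomy metrics}, Nuclear Phys. B \textbf{611} (2001), 179--204.

\bibitem{Bry} R.~Bryant, \emph{Metrics with exceptional holonomy}, Ann. of Math. \textbf{126} (1987), 525--576.

\bibitem{BS} R.~Bryant and S.~Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58} (1989), 829--850.

\bibitem{CdlO} P.~Candelas and X.~de la Ossa, \emph{Comments on conifolds}, Nuclear Phys. B \textbf{342} (1990), 246--268.

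\bibitem{CS} R.~Cleyton and A.~Swann, \emph{Cohomogeneity-one \gt--structures}, J. Geom. Phys. \textbf{44} (2002), 202--220.

\bibitem{FHN} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Infinitely many new families of complete cohomogeneity one \gt--manifolds: \gt\ analogues of the Taub--NUT and Eguchi--Hanson spaces}, J. Eur. Math. Soc. \textbf{23} (2021), 2153--2220; arXiv:1805.02612.

\bibitem{FHN2} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Complete noncompact \gt--manifolds with ALC asymptotics}, arXiv:2604.14704.

\bibitem{Hit} N.~Hitchin, \emph{Stable forms and special metrics}, Contemp. Math. \textbf{288} (2001), 70--89.

\bibitem{HHPRW} K.~Hori, K.~Hosomichi, D.~Page, R.~Rabad\'an and J.~Walcher, \emph{Non-perturbative orientifold transitions at the conifold}, J. High Energy Phys. (2005), no.~10, 026; arXiv:hep-th/0506234.

\bibitem{MS} T.~B.~Madsen and S.~Salamon, \emph{Half-flat structures on $S^3\times S^3$}, Ann. Global Anal. Geom. \textbf{44} (2013), 369--390.

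\bibitem{SH} F.~Schulte-Hengesbach, \emph{Half-flat structures on Lie groups}, PhD thesis, Universit\"at Hamburg, 2010.

\bibitem{St} M.~Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. \textbf{80} (1993), 151--163.

\end{thebibliography}

\end{document}
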